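\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\vv}{\mathrm v}
\newcommand{\hh}{\mathrm h}
\newcommand{\dn}{{\downarrow}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Complementary series and the unitary dual]{On complementary series and the unitary dual of real symplectic and odd orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every irreducible representation of $\Sp_{2n}(\R)$ or of $\SO(p,q)$, $p+q$ odd, with real infinitesimal character is induced from a representation $\sigma$ with half-integral infinitesimal character and from representations of general linear groups with no half-integral coordinate. We classify the representations of general linear groups that appear in this way in unitary representations, in all ranks, and we compute their characters. We then describe all unitary representations with a given $\sigma$ by three combinatorial rules, in which $\sigma$ enters through two invariants defined modulo $2$. This reduces the unitary dual of these groups, explicitly, to signature problems at half-integral infinitesimal characters.
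\end{abstract}

\maketitle

\section{Introduction}

The unitary dual of a reductive group over a local field is expected to consist of a rigid part, largely of automorphic origin, together with complementary series. For $p$-adic groups, Hazeltine, Jiang, Liu, Lo and Zhang \cite{HJLLZ24} proposed a precise way of generating it from Arthur representations. For a classical group, any description of this kind has to answer two questions.
\begin{enumerate}
\item What happens at half-integral infinitesimal characters, where the Arthur representations with real infinitesimal character live?
\item Which continuous families can be attached to a given half-integral representation?
\end{enumerate}
For $p$-adic symplectic and split odd orthogonal groups, the first question was answered in good parity by Atobe and M\'inguez \cite{AM25} and in purely bad parity by Lo \cite{Lo26}. The second was answered for twists of Speh representations by exponents less than $\frac12$ in \cite{HJLLZ25,AM25}, and in corank four in \cite{LLW26}.

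This paper answers the second question over $\R$, for $G=\Sp_{2n}(\R)$ and for $G=\SO(p,q)$ with $p+q$ odd. There is no restriction on the rank, the $K$-types or the size of the exponents.

By \cite[Theorem 16.10]{Kna86} and the classification for $\GL_n(\R)$, it suffices to treat real infinitesimal characters. We call a representation \emph{half-integral} if the coordinates of its infinitesimal character lie in $\frac12\Z$. For $0<x<\frac12$, a representation of $\GL_m(\R)$ is \emph{on the line $x$} if its coordinates lie in $x+\Z$. Every irreducible representation of $G$ with real infinitesimal character can be written uniquely as an irreducible induction
\begin{equation}\label{decomp}
\pi=\tau_1\times\cdots\times\tau_r\rtimes\sigma,
\end{equation}
where $\sigma$ is half-integral and $\tau_i$ is on the line $x_i$, with $0<x_1<\cdots<x_r<\frac12$ (\S\ref{sec nonint}). We call the $\tau_i$ the \emph{components} of $\pi$.

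\subsection{The components of unitary representations}
Let $T$ be the tree of type $D_\infty$. Its vertices are $0^+,0^-,1,2,\dots$, and its edges join $0^\pm$ to $1$ and $a$ to $a+1$ for $a\geq1$. Let $\delta_{0^+}$ and $\delta_{0^-}$ be the trivial and sign characters of $\R^\times$. For $a\ge1$, let $\delta_a$ be the discrete series of $\GL_2(\R)$ with infinitesimal character $(\frac a2,-\frac a2)$. Put $\nu=|\det|$ and $Q=T\times\Z_{>0}$. For a vertex $k=(a,b)\in Q$, the Speh representation $u_k$ is the Langlands quotient of
\[\delta_a\nu^{\frac{b-1}2}\times\delta_a\nu^{\frac{b-3}2}\times\cdots\times\delta_a\nu^{\frac{1-b}2}.\]

The \emph{vertical} neighbors $\vv(k)$ of $k$ are the vertices $(a,b\pm1)\in Q$. The \emph{horizontal} neighbors $\hh(k)$ are the $(a',b)$ with $a'$ adjacent to $a$ in $T$. Put $\partial k=\vv(k)\cup\hh(k)$. We call $k$ \emph{integral} if $a+b$ is odd, reading $0^\pm$ as $0$. Draw an arrow $k\to j$ if $k$ is integral and $j\in\vv(k)$, or if $k$ is not integral and $j\in\hh(k)$. Each pair of neighbors is then joined by exactly one arrow. In the lattice $\Z^{(Q)}$ with basis $\one_k$, put
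\[\beta_k=\sum_{j\to k}\one_j-\sum_{k\to j}\one_j .\]

\begin{defn}\label{def play}
Let $g\in\Z^{(Q)}$. For a word $w=k_1\cdots k_n$ in $Q$, put $e(w)=g+\beta_{k_1}+\cdots+\beta_{k_n}$. The word is a \emph{play} from $g$, with \emph{position} $e(w)$, if
\begin{itemize}
\item the $k_i$-coordinate of $e(k_1\cdots k_{i-1})$ is $-1$ for every $i$, and
\item between any two occurrences of a vertex there is one of its neighbors.
\end{itemize}
The empty word is a play. We call $g$ \emph{admissible} if there are only finitely many plays and every position has all coordinates $\geq-1$. We then let $R(g)$ be the set of vertices that occur in some play.
\end{defn}

On the line $x$, put $X_k=u_k\nu^{x}$ if $k$ is integral and $X_k=u_k\nu^{x-1/2}$ otherwise. Write $X^e=\prod_kX_k^{e_k}$. For admissible $g$ we set
\[Z_x(g)=\sum_{e}X^e\qquad\text{(sum over the distinct positions $e$)},\]
an element of the fraction field of the Grothendieck ring of the groups $\GL_m(\R)$.

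\begin{thm}\label{thm components}
Let $0<x<\frac12$.
\begin{enumerate}
\item For admissible $g$, the element $Z_x(g)$ is the class of an irreducible representation $\tau_x(g)$. Different $g$ give different representations.
\item An irreducible representation on the line $x$ is a component of a unitary representation of some $\Sp_{2n}(\R)$ if and only if it is one of the $\tau_x(g)$. The same holds for the groups $\SO(p,q)$ with any fixed odd value of $p-q$.
\end{enumerate}
\end{thm}

\subsection{The unitary dual}
We add finite subsets of $Q$ by symmetric difference, and we put $U_O=\prod_{k\in O}u_k$. For an irreducible half-integral $\sigma$, define
\[\cO(\sigma)=\{O\ |\ U_O\nu^{1/4}\rtimes\sigma\text{ is unitary}\}.\]
If this set is not empty, it is a coset of a group $\cO^0(\sigma)$. That group consists of the sets $O$ for which the normalized self-intertwining operator of $U_O\rtimes\sigma$ is a scalar (Proposition \ref{prop coset}). For a vertex $k$ with $\partial k\in\cO^0(\sigma)$, choose $O\in\cO(\sigma)+\{k\}+\vv(k)$ and put
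\begin{equation}\label{kappa}
\kappa_k(\sigma)=\begin{cases}0&\text{if }u_k\nu^{2/3}\times U_O\nu^{1/4}\rtimes\sigma\text{ is unitary},\\ 1&\text{otherwise.}\end{cases}
\end{equation}
This does not depend on $O$. The exponents $\frac14$ and $\frac23$ may be moved arbitrarily close to $0$ and $\frac12$. So both invariants are signature data of intertwining operators at half-integral infinitesimal characters.

For $\pi$ as in \eqref{decomp}, put $t_{i,k}=x_i$ if $k$ is integral and $t_{i,k}=\frac12-x_i$ otherwise. Our main result is the following.

\begin{thm}[Unitary dual]\label{thm main}
The representation $\pi=\tau_1\times\cdots\times\tau_r\rtimes\sigma$ is unitary if and only if $\tau_i=\tau_{x_i}(g_i)$ with $g_i$ admissible for every $i$, and the following hold, where $R_i=R(g_i)$.
\begin{enumerate}
\item[(U1)] The set of vertices at which $g_1+\cdots+g_r$ is odd belongs to $\cO(\sigma)$, and $\partial k\in\cO^0(\sigma)$ for every $k\in R_1\cup\cdots\cup R_r$.
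\item[(U2)] If an integral vertex of $R_i$ has a neighbor in $R_{l}$, then $x_i\geq x_{l}$.
\item[(U3)] For every $i$ and every $k\in R_i$,
\[\sum_{l\,:\,t_{l,k}>t_{i,k}}(g_{l})_k\equiv\kappa_k(\sigma)\pmod 2 .\]
\end{enumerate}
\end{thm}

The components need not be products of twisted Speh representations (Example \ref{ex GL3}). They become so after one unitary induction.

\begin{cor}\label{cor stable}
If $\pi$ is unitary, there is a product $\Sigma$ of representations $u_k\nu^y\times u_k\nu^{-y}$, $0<y<\frac12$, such that $\Sigma\rtimes\pi$ is a multiplicity free direct sum of representations $u_{k_1}\nu^{y_1}\times\cdots\times u_{k_m}\nu^{y_m}\rtimes\sigma$ with $0<y_i<\frac12$.
\end{cor}

When $\sigma$ is of Arthur type, these summands are the Archimedean analogues of the complementary Arthur representations of \cite{HJLLZ24}.

We do not answer the first question. In particular, we give no closed formula for $\cO(\sigma)$ and $\kappa_k(\sigma)$ in terms of the Langlands data of $\sigma$, so Theorem \ref{thm main} is a classification relative to these invariants. Theorem \ref{thm components} does not involve them. The conjecture of \cite{HJLLZ24} concerns non-Archimedean fields, and nothing here proves or disproves it.

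\subsection{Earlier work and methods}
The unitary dual is known for $\GL_n(\R)$ \cite{Vog86,Tad09} and for complex classical groups \cite{Bar89}. For the split groups considered here, the spherical \cite{Bar10} and generic \cite{LMT04} parts are known in all ranks. Rule (U3) has the same shape as the interlacing conditions in those two papers. For every real group, the unitarity of an individual representation can be decided by the algorithm of \cite{ALTV20} or expressed through Hodge filtrations \cite{DV23}. The search region is bounded by \cite{DM24}, and Arthur packets are unitary \cite{AIMV26}. These general results do not list the unitary representations, and our proof does not use them.

We follow the external approach of Tadi\'c \cite{Tad93}. Inducing with Speh representations and exploiting semisimplicity is the central idea of \cite{AM25}, and \cite{Lo26} iterates it to move towards Arthur representations. Section \ref{sec products} carries over to $\GL_n(\R)$ the arguments of Kang, Kashiwara, Kim and Oh \cite{KKKO15,KKKO18}, which Lapid and M\'inguez \cite{LM18} adapted to $p$-adic groups. The use of Laurent expansions of simple objects comes from \cite{HL16,KK19}. The partially ordered sets in \S\ref{sec heaps} resemble minuscule heaps \cite{Ste01}.

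The paper is organized as follows. In \S\ref{sec prelim} we state the known results that we use. In \S\ref{sec products} we study socles and cosocles of products. In \S\ref{sec Laurent} we expand irreducible representations as Laurent polynomials in the $X_k$. In \S\ref{sec heaps} we show that the $\tau_x(g)$ are exactly the irreducible representations in whose expansion no exponent is less than $-1$. In \S\ref{sec invariants} we study $\cO(\sigma)$ and $\kappa_k(\sigma)$. The main results are proved in \S\ref{sec proof}.

\section{Notation and Preliminaries}\label{sec prelim}

\subsection{Intertwining operators}
Representations are Casselman--Wallach representations, and subrepresentations are closed. We write $\times$ and $\rtimes$ for normalized parabolic induction to general linear and classical groups. The involution $\iota(g)=w_0\,{}^tg^{-1}w_0^{-1}$ satisfies $(U\times V)^\iota\cong V^\iota\times U^\iota$, and $U^\iota\cong U^\vee$ for irreducible $U$. Hence, for irreducible $U$ and $V$, the cosocle of $U\times V$ is isomorphic to the socle of $V\times U$. The \emph{mirror image} of a statement is obtained by applying $\iota$.

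The standard intertwining operators
\[J_{U,V}(\epsilon):U\nu^\epsilon\times V\to V\times U\nu^\epsilon,\qquad J_{U,\pi}(\epsilon):U\nu^\epsilon\rtimes\pi\to U^\iota\nu^{-\epsilon}\rtimes\pi\]
are non-zero, meromorphic and functorial, and they factor according to induction in stages \cite{VW90}. In particular,
\begin{equation}\label{factor}
J_{U,V\rtimes\pi}\text{ is the composite of the operators induced from }J_{U,V},\ J_{U,\pi},\ J_{V,U^\iota}.
\end{equation}
For irreducible inducing data, the composite of such an operator with the reverse one is a scalar function. The \emph{leading coefficient} of an operator is its first non-zero Laurent coefficient at $\epsilon=0$. It is invertible if the source is irreducible at $\epsilon=0$.

\subsection{Speh representations}
The $u_k$ are unitary and self-dual. Their coordinates are integers if $k$ is integral, and lie in $\frac12+\Z$ otherwise.

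\begin{thm}[\cite{Vog86,Tad09}]\label{thm GL}
Any product of representations $u_k$ and $u_k\nu^y\times u_k\nu^{-y}$, $0<y<\frac12$, is irreducible and unitary. For $y$ slightly larger than $\frac12$, the representation $u_k\nu^y\times u_k\nu^{-y}$ is not unitary.
\end{thm}

The next result describes the ends of these complementary series. It is recorded for $\GL_n(\R)$ in \cite{BR10}, in the discussion of character formulas and ends of complementary series.

\begin{thm}\label{thm T}
In the Grothendieck ring, $u_k\nu^{1/2}\times u_k\nu^{-1/2}=U_{\vv(k)}+U_{\hh(k)}$.
\end{thm}

\subsection{Non-integral induction}\label{sec nonint}
We use the following standard consequence of \cite{SV80} and \cite{HS83}.

\begin{prop}\label{prop nonint}
Let $\pi'$ be an irreducible representation of a classical group with no coordinate in $\pm x+\Z$, where $0<x<\frac12$. On representations on the line $x$, the functor $V\mapsto V\rtimes\pi'$ is exact and fully faithful, and it preserves irreducibility. For irreducible $V$ we have $V\rtimes\pi'\cong V^\vee\rtimes\pi'$. Likewise, if $U$ and $V$ are irreducible and no coordinate of $U$ differs from a coordinate of $V$ by an integer, then $U\times V\cong V\times U$ is irreducible.
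\end{prop}

Indeed, no root of the nilradical $\mathfrak n$ is integral in these situations. So induction preserves irreducibility, and the inducing representation is recovered as the summand of $H_0(\mathfrak n,\cdot)$ with its own infinitesimal character. Sorting the Langlands data of $\pi$ by classes modulo $\Z$ now gives the decomposition \eqref{decomp}.

\subsection{Hermitian forms}\label{sec forms}
Our classical groups have compact Cartan subgroups, so their irreducible representations with real infinitesimal character are Hermitian \cite{ALTV20}. We use the following facts \cite{Tad93,Vog84}.
\begin{enumerate}
\item[(H1)] If $U$ is unitary and $\pi$ is Hermitian, then the induced form on $U\rtimes\pi$ is definite if and only if the form on $\pi$ is.
\item[(H2)] Unitarity is constant on a connected family of irreducible Hermitian induced representations. If the family is unitary, so are all constituents at its boundary.
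\item[(H3)] Suppose that a one-parameter Hermitian family has exactly two constituents at a point, both unitary, and that they lie in layers of the Jantzen filtration at distance $d$. If $d$ is odd, the family is unitary on exactly one side of the point. If $d$ is even, it is unitary on both sides or on neither.
\end{enumerate}
The integer $d$ is the difference between the orders of the elementary divisors of the intertwining operator. By (H3) and Theorems \ref{thm GL} and \ref{thm T},
\begin{equation}\label{odd}
d\text{ is odd for the operator on }u_k\nu^{1/2+\epsilon}\times u_k\nu^{-1/2}.
\end{equation}

\section{Products of representations of $\GL_n(\R)$}\label{sec products}

\begin{lemma}\label{lem three}
Let $M_1,M_2,M_3$ be non-zero. Let $X\subset M_1\times M_2$ and $Y\subset M_2\times M_3$ be subrepresentations.
\begin{enumerate}
\item If $X\times M_3\subset M_1\times Y$, there is $N\subset M_2$ with $X\subset M_1\times N$ and $N\times M_3\subset Y$.
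\item If $M_1\times Y\subset X\times M_3$, there is $N\subset M_2$ with $Y\subset N\times M_3$ and $M_1\times N\subset X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) is the mirror image of (1). Let $M_i$ be a representation of $\GL_{n_i}(\R)$. Identify the open cell of the Grassmannian carrying $M_2\times M_3$ with the space of $n_3\times n_2$ matrices. Let $N$ be the set of $v\in M_2$ such that $Y$ contains the section $\phi\otimes v\otimes m$ for every test function $\phi$ on this cell and every $m\in M_3$. This is a subrepresentation. Translates of the cell cover the Grassmannian, so $N\times M_3\subset Y$.

Let $f\in X$ and $m\in M_3$, and let $\Phi$ be a test function on the $n_3\times(n_1+n_2)$ matrices. The section $\Phi\otimes f\otimes m$ of $X\times M_3$ lies in $M_1\times Y$. Restrict it to $\GL_{n_2+n_3}(\R)$ and apply a continuous functional $\ell$ on $M_1$. This gives the element $\phi\otimes(\ell\otimes1)f(1)\otimes m$ of $Y$, where $\phi$ is the restriction of $\Phi$. Hence $(\ell\otimes1)f(1)\in N$ for all $f$ and $\ell$, which means that $X\subset M_1\times N$.
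\end{proof}

Let $\lambda(U,V)$ be the order of the pole of $J_{U,V}$ at $0$, and let $r_{U,V}$ be the leading coefficient. Passing to subquotients does not increase $\lambda$. If $U$ is irreducible, then
\begin{equation}\label{add}
\lambda(U,V_1\times V_2)=\lambda(U,V_1)+\lambda(U,V_2),\qquad\lambda(V_1\times V_2,U)=\lambda(V_1,U)+\lambda(V_2,U).
\end{equation}
Indeed, the composite of $r_{U,V_1}\times1$ and $1\times r_{U,V_2}$ is non-zero by Lemma \ref{lem three}(1) with $M_2=U$. The second formula is the mirror image of the first.

For irreducible $U$ and $V$, let $\mu(U,V)$ be the order of the pole of the scalar $J_{V,U}(-\epsilon)J_{U,V}(\epsilon)$. Put
\[d(U,V)=\lambda(U,V)+\lambda(V,U)-\mu(U,V)\geq0 .\]
Then $d(U,V)=0$ if and only if $r_{U,V}$ is invertible. For a constituent $S$ of a product $V_1\times V_2$ of irreducible representations, we have $\mu(U,S)=\mu(U,V_1)+\mu(U,V_2)$. Hence
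\begin{equation}\label{sub}
\begin{gathered}
d(U,S)\leq d(U,V_1)+d(U,V_2),\\
\lambda(U,S)=\lambda(U,V_1)+\lambda(U,V_2)\quad\text{if } d(U,V_1)=d(U,V_2)=0 .
\end{gathered}
\end{equation}

\begin{prop}\label{prop head}
Suppose that $U\times U$ and $V$ are irreducible.
\begin{enumerate}
\item The cosocle of $U\times V$ is irreducible and occurs once. It is the only constituent $S$ with $\lambda(U,S)=\lambda(U,U)+\lambda(U,V)$.
\item For fixed $U$, the cosocle determines $V$.
\item The same statements hold for the socle, with the arguments of $\lambda$ exchanged.
\item $U\times V$ is irreducible if and only if $d(U,V)=0$. Otherwise $d(U,S)<d(U,V)$ for every constituent $S$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W\neq0$ and $r=r_{U,W}$. Since $r_{U,U}$ is a scalar, $r_{U,W\times U}$ is a multiple of $r\times1$. By functoriality it maps $U\times Y$ into $Y\times U$, for every $Y\subset W\times U$. Thus $U\times Y\subset r^{-1}(Y)\times U$, and Lemma \ref{lem three}(2) gives $N\subset W$ with
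\begin{equation}\label{star}
Y\subset N\times U,\qquad r(U\times N)\subset Y.
\end{equation}

Take $W=V$. By \eqref{star}, every $Y\neq0$ contains the image $S_0$ of $r$. So $S_0$ is the socle of $V\times U$ and the cosocle of $U\times V$, and it is irreducible. The operator $r_{U,U\times V}$ is a multiple of $1\times r$ and kills $U\times\ker r$. Hence $\lambda(U,S)<\lambda(U,U)+\lambda(U,V)$ for the constituents $S$ of $\ker r$. On the other hand, $r\times1$ is non-zero on $U\times S_0$ by Lemma \ref{lem three}(2), so equality holds for $S_0$. This proves (1).

Suppose that $V'\not\cong V$ gives the same cosocle $S_0$. Then $\lambda(U,V')=\lambda(U,V)$ by (1). Apply \eqref{star} to $W=V\oplus V'$ and to a diagonal copy $Y$ of $S_0$. We get $N=W$ and $S_0\oplus S_0\subset Y$, which is absurd. This proves (2), and (3) is the mirror image.

Finally, $U\times V$ is irreducible exactly when $\ker r=0$. If it is reducible, no constituent is both the socle and the cosocle. So (4) follows from (1) and (3).
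\end{proof}

By \eqref{sub} and Part (4), a product of twisted Speh representations is irreducible if the products of pairs of its factors are.

\begin{lemma}\label{lem pairs}
Let $z$ be real with $|z|<\frac32$. Then $u_j\nu^z\times u_k$ is irreducible unless $j=k$ and $|z|=1$.
\end{lemma}

\begin{proof}
Use Theorem \ref{thm GL} if $|z|<1$, and Proposition \ref{prop nonint} if $|z|>1$. It remains to treat $Y=u_j\nu^{1/2}\times u_k\nu^{-1/2}$ for $j\ne k$. By Theorem \ref{thm T},
\[Y\times Y^\vee=(U_{\vv(j)}+U_{\hh(j)})(U_{\vv(k)}+U_{\hh(k)})\]
in the Grothendieck ring. The right side is a sum of four self-dual irreducible representations with different Langlands data. If $Y$ had two composition factors $S$ and $S'$, then $S\times S'^\vee$ and its contragredient $S'\times S^\vee$ would have the same constituents. This contradicts multiplicity one.
\end{proof}

\section{Laurent expansions}\label{sec Laurent}

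Fix $0<x<\frac12$, and let $A$ be the Grothendieck ring of representations on the line $x$. By the Langlands classification, $A$ is a polynomial ring in the twists $\delta_a\nu^s$ on that line. Put $X'_k=X_k\nu^{-1}$ if $k$ is integral and $X'_k=X_k\nu$ otherwise. Theorem \ref{thm T} becomes
\begin{equation}\label{exchange}
X_kX_k'=\prod_{k\to j}X_j+\prod_{j\to k}X_j=(1+X^{\beta_k})\prod_{k\to j}X_j .
\end{equation}
By Lemma \ref{lem pairs}, all monomials in the $X_j$ are irreducible. So are all monomials in $X_k'$ and the $X_j$ with $j\neq k$. Different monomials in the $X_j$ have different Langlands data, so the $X_j$ are algebraically independent. The $\beta_k$ are linearly independent, because $\beta_{(a,b)}$ has a single non-zero entry above row $b$, at $(a,b+1)$.

\begin{lemma}\label{lem Laurent}\
\begin{enumerate}
\item $A$ is contained in $\Z[X_k^{\pm1}:k\in Q]$, and classes of representations have non-negative coefficients.
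\item A Laurent polynomial lies in $A$ if and only if, for all $k$ and all $n>0$, its coefficient of $X_k^{-n}$ is divisible by $(1+X^{\beta_k})^n$. For the class of a representation, the quotients have non-negative coefficients.
\item The exponent vectors occurring in an irreducible representation are congruent modulo $\sum_k\Z\beta_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Equation \eqref{exchange} is the exchange relation of the quiver $Q$ at $k$. Mutating at all integral vertices, or at all the others, reverses the arrows of $Q$: the two new diagonal arrows in each square cancel. By Theorem \ref{thm T}, these two operations, applied alternately, produce every twist of every $u_k$ on the line. Each twist needs only finitely many mutations. So the generators of $A$ are cluster variables. By the Laurent phenomenon \cite{FZ02}, elements of $A$ are Laurent polynomials in the $X_j$, and also in the cluster obtained by replacing one $X_k$ with $X'_k$. The latter is equivalent to the divisibility at $k$ in (2). After clearing denominators, the coefficients in either expansion are multiplicities of irreducible representations. This gives both positivity statements.

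Conversely, a Laurent polynomial with the divisibility property lies in $A[X_j^{-1}:j\neq k]$ for every $k$. The $X_k$ are distinct primes of the factorial ring $A$. Indeed, a factor of $X_k$ is a Laurent monomial up to sign, and a monomial in $A$ has no negative exponent. So the polynomial lies in $A$.

Statement (3) holds for cluster variables \cite{FZ07}, and hence for standard modules. It passes to their constituents by positivity.
\end{proof}

We call the exponent vectors $e$ occurring in $V$ the \emph{terms} of $V$. After a base point $e_0$ is fixed, the \emph{heights} $n_k(e)\in\Z$ are defined by $e=e_0+\sum_k n_k(e)\beta_k$. Let $R(V)$ be the finite set of $k$ for which $n_k$ is not constant on the terms of $V$.

\begin{prop}\label{prop heights}
Let $V$ be irreducible on the line $x$, and let $k\in Q$.
\begin{enumerate}
\item For large $N$, the height $n_k$ is constant on each constituent of $X_k^N\times V$. The cosocle is $X_k^N$ times the part of $V$ on which $n_k$ is minimal. The socle is $X_k^N$ times the part on which $n_k$ is maximal.
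\item $X_k\times V$ is irreducible if and only if $k\notin R(V)$. In that case $e_k\geq0$ for all terms $e$.
\item There is a term $g(V)$, with coefficient one, at which all heights are minimal. It determines $V$.
\end{enumerate}
\end{prop}

\begin{proof}
Extend $\lambda(X_j,X_k)$ to a bilinear form on $\Z^{(Q)}$, and put $\lambda_k=\lambda(\one_k,\cdot)$. If $e$ is a term of $V$, then $X^{m+e}$ is a constituent of $X^m\times V$ for suitable $m$. By \eqref{add} and \eqref{sub},
\begin{equation}\label{lambdak}
\lambda_k(e)\leq\lambda(X_k,V),\quad\text{with equality for all terms if }d(X_k,V)=0 .
\end{equation}

Let $\beta_j'=\pm\beta_j$ be the exponent vector of the socle of $X_j\times X'_j$ minus that of the cosocle. For $j\neq k$ we have $\lambda_k(\beta'_j)=0$, by \eqref{sub} and Lemma \ref{lem pairs}. Also $\lambda_k(\beta'_k)<0$, by Proposition \ref{prop head}. The two constituents of $X_j\times X_j'$ have the same $\mu(X_k,\cdot)$. It follows that $\lambda(\beta_j',\beta_k')=-\lambda(\beta_k',\beta_j')$. For neighbors $j$ and $k$, this says that $(\beta'_j)_k$ and $(\beta'_k)_j$ have opposite signs, as do $(\beta_j)_k$ and $(\beta_k)_j$. So the sign in $\beta'_k=\pm\beta_k$ does not depend on $k$. It is $+$ at $k=(0^+,1)$, because $\nu^x\times\nu^{x-1}$ has a one-dimensional quotient. Therefore, on the terms of $V$,
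\[\lambda_k=\text{constant}-c_kn_k\qquad\text{with }c_k>0.\]

By Proposition \ref{prop head}(4), for large $N$ every constituent $S$ of $X_k^N\times V$ has $d(X_k,S)=0$. So $n_k$ is constant on $S$, by \eqref{lambdak}. Proposition \ref{prop head} for $U=X_k^N$ shows that the cosocle is the only constituent with the largest value of $\lambda(X_k,S)$. The socle is the only one with the largest value of $\lambda(S,X_k)$, that is, with the smallest value of $\lambda(X_k,S)$. This proves (1). The equivalence in (2) follows from (1) and \eqref{lambdak}, and the last assertion of (2) follows from Lemma \ref{lem Laurent}(2).

For (3), let $U=\prod_{k\in R(V)}X_k^N$ with $N$ large. All heights are constant on each constituent of $U\times V$, so these constituents are monomials. Write the cosocle as $UX^g$. Proposition \ref{prop head}(1) gives $\sum_{k\in R(V)}\lambda_k(g)=\sum_{k\in R(V)}\lambda(X_k,V)$. By \eqref{lambdak}, every $\lambda_k$ is maximal at $g$. The remaining assertions follow from Proposition \ref{prop head}(1) and (2), using the same sufficiently large $U$ for two given representations.
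\end{proof}

\section{Admissible vectors}\label{sec heaps}

\subsection{Heaps}
Fix $g$ and a play $w$ from $g$. A vertex $k$ is \emph{removable} if it occurs in $w$ and no neighbor of $k$ occurs after its last occurrence. In that case $e(w)_k=-1$. It is \emph{playable} if $e(w)_k=-1$ and it is not removable, that is, if $wk$ is a play.

The \emph{heap} of $w$ is the set of its letters, with the partial order generated by the following rule: an earlier letter is smaller than a later one if their vertices are equal or neighbors. We call the vertex of a letter its \emph{label}. Exchanging two consecutive letters whose labels are distinct and not neighbors gives another play. So every order ideal $I$ of the heap, listed in any compatible order, is a play, with a position $e(I)$. We write $\dn s$ for the ideal generated by $s$, and $\lessdot$ for the covering relation.

\begin{lemma}\label{lem rows}
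Let $w$ be a play such that the positions of all shorter plays have all coordinates $\geq-1$. Then a vertex in the highest or the lowest row met by $w$ occurs at most once in $w$.
\end{lemma}

\begin{proof}
If $s\lessdot t$, the labels are neighbors. The arrow goes from the label of $s$ to that of $t$. Otherwise the position of $\dn t\setminus\{s,t\}$ would have a coordinate $-2$. So saturated chains are directed paths in $Q$, and their steps are alternately vertical and horizontal. A saturated chain is determined by its first element and its labels. We call $p_1\lessdot p_2\lessdot p_3\lessdot p_4$ a \emph{hook} if its labels go around a square of $Q$.

\emph{Step 1: no hook fills the interval $[p_1,p_4]$.} Suppose that one does. Let $k$ and $j$ be the labels of $p_1$ and $p_4$, so that $j\to k$. The set $I=\dn p_4\setminus\{p_1,\dots,p_4\}$ is an ideal. The letter $p_1$ raises the $j$-coordinate by one, $p_2$ does not change it, and $p_3$ lowers it by one. So $e(I)_j=e(I)_k=-1$. If $j$ were playable after $I$, playing it would make the $k$-coordinate $-2$. Hence $j$ is removable, and $I$ has a maximal element $p_0$ with label $j$. Then $p_0\lessdot p_1\lessdot p_2\lessdot p_3$ is again a hook that fills its interval. Repeating this contradicts the finiteness of the heap.

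\emph{Step 2: if a hook begins with a vertical step, then exchanging its two vertical steps gives another saturated chain from $p_1$ to $p_4$.} We use induction on the size of $[p_1,p_4]$. By Step 1 there is a second saturated chain from $p_1$ to $p_4$. If it has three steps, it is the one we want.

Suppose that it is longer. By induction we may permute its vertical steps arbitrarily, keeping its end points and its walk in $T$. The vertical steps sum to zero. Arrange them to alternate, starting in the direction of $p_1\lessdot p_2$. Since $T$ is a tree, the walk in $T$ must cross the edge used by $p_2\lessdot p_3$ in the same direction. It does so after an even number of horizontal steps, hence in the row of $p_2$. So the chain contains $q\lessdot q'$ with the labels of $p_2$ and $p_3$. Elements with equal labels are comparable, so $p_2\leq q<q'\leq p_3$. Thus $q=p_2$ and $q'=p_3$, and the chain is the hook itself. This contradicts its length.

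\emph{Step 3.} Two letters with the same label are joined by a saturated chain. Its vertical steps sum to zero, and there is at least one. By Step 2, its first vertical step can be made to go in either direction. So $w$ meets the rows above and below that label.
\end{proof}

\begin{lemma}\label{lem ideals}
Let $g$ be admissible, and let $P$ be the heap of a longest play. Then every play is an ideal of $P$, listed in a compatible order. The map $I\mapsto e(I)$ is a bijection from ideals to positions, and $Z_x(g)\in A$.
\end{lemma}

\begin{proof}
Two neighbors are never playable at the same time, since playing one of them would give a coordinate $-2$. Suppose that $k$ is playable after an ideal $I$, and play the rest of $P$. As long as $k$ has not been played, no neighbor of $k$ is played, and $k$ remains playable. So $k$ is eventually played, and that letter can be added directly to $I$. The first assertion follows by induction.

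An ideal is determined by the number of its letters with each label, and the $\beta_k$ are independent. This gives the bijection. The positions with $e_k=-1$ come in pairs $e,e+\beta_k$, according as $k$ is playable or removable. So Lemma \ref{lem Laurent}(2) shows that $Z_x(g)\in A$.
\end{proof}

\subsection{The representations $\tau_x(g)$}

\begin{prop}\label{prop exist}
If $g$ is admissible, then $Z=Z_x(g)$ is the class of an irreducible representation $V$, and $g(V)=g$.
\end{prop}

\begin{proof}
We use induction on $|P|$. If $P$ is empty, then $g\geq0$ and $Z$ is a monomial. Otherwise, by Lemma \ref{lem rows}, some vertex $k$ labels exactly one element $s\in P$. Write $Z=Z^0+Z^1$, where $Z^1$ is the sum over the ideals containing $s$.

For $N\geq1$, the vectors $g+N\one_k$ and $e(\dn s)+N\one_k$ are admissible. Their plays are, respectively, the plays from $g$ avoiding $k$ and the continuations of $\dn s$. For the second claim, note that $k$ is the only removable vertex after $\dn s$. By induction, $X_k^NZ^0$ and $X_k^NZ^1$ are irreducible.

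Write $Z=\sum_V a_VV$, with $V$ irreducible and $a_V\neq0$, and measure heights from $g$. This is possible because, by Lemma \ref{lem Laurent}(3), only representations with terms in $g+\sum_j\Z\beta_j$ occur. By Propositions \ref{prop heights}(1) and \ref{prop head}(2), the parts of the various $V$ of minimal height $n_k$ become distinct irreducible representations after multiplication by $X_k^N$. So they cannot cancel. The same is true of the parts of maximal height. Hence $n_k\in\{0,1\}$ on every $V$ that occurs. Moreover, exactly one $V=V_0$ takes the value $0$, exactly one $V=V_1$ takes the value $1$, and both have coefficient one.

If $V_0\neq V_1$, then $V_0=Z^0$. But $n_k$ is constant on $Z^0$, and $Z^0$ has a term with $e_k=-1$. This contradicts Proposition \ref{prop heights}(2). Thus $Z=V_0$.
\end{proof}

\begin{prop}\label{prop converse}
Let $V$ be irreducible on the line $x$, and suppose that every term of $V$ has all coordinates $\geq-1$. Then $g=g(V)$ is admissible and $V=\tau_x(g)$.
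\end{prop}

\begin{proof}
It suffices to show that every position is a term of $V$. Then $g$ is admissible, and Propositions \ref{prop exist} and \ref{prop heights}(3) give $V=\tau_x(g)$. We use induction on the size of $R=R(V)$, and we measure heights from $g$. If $R$ is empty, there is no non-empty play.

Let $k\in R$, and let $N$ be large. The induction hypothesis applies to each constituent $S$ of $X_k^N\times V$. So the terms of $S$ are the positions of the plays from $g(S)$. Taking for $S$ the cosocle, we obtain:
\begin{equation}\label{avoid}
\text{the terms of $V$ with $n_k=0$ are the positions of the plays from $g$ that avoid $k$.}
\end{equation}

Suppose that $w$ is a shortest play whose position is not a term. Its letters lie in $R$, by Proposition \ref{prop heights}(2). Every vertex of $R$ occurs in it, by \eqref{avoid}. Lemma \ref{lem rows} applies to $w$. If $R=\{k\}$, then $w=k$. But $g+\beta_k$ is a term, by the positivity in Lemma \ref{lem Laurent}(2). So $|R|\geq2$.

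By Lemma \ref{lem rows}, there are two distinct vertices $k$ and $k'$ that occur exactly once in $w$, as letters $s$ and $s'$. We may assume that $s'\notin I=\dn s$. Then $e(I)$ is a term, by \eqref{avoid}. Let $S$ be a constituent of $X_k^N\times V$ having $e(I)+N\one_k$ as a term. Then $g'=g(S)-N\one_k$ is a term of $V$ with $n_k(g')=1$, and its heights are at most those of $e(I)$. In particular $n_{k'}(g')=0$.

By \eqref{avoid} and Lemma \ref{lem ideals}, both $g'$ and $e(I)$ are positions of ideals in the heap of a longest play avoiding $k'$. In that heap, $I$ is the smallest ideal containing a letter $k$. Hence $g'=e(I)$. The letters of $w$ outside $I$ now form a play from $g(S)$. So $e(w)$ is a term of $V$, a contradiction.
\end{proof}

\begin{remark}
The Langlands data of $\tau_x(g)$ can be read from $Z_x(g)$. In a product of irreducible representations, the constituent whose Langlands data is the sum of those of the factors occurs once and has exponents of strictly largest norm. Let $\phi_k$ be the Langlands data of $X_k$. Then the Langlands data of $\tau_x(g)$ is $\sum_ke_k\phi_k$, for the position $e$ that maximizes $\sum_k e_k\|\phi_k\|^2$. Here $\|\phi_k\|$ is the norm of the vector of exponents.
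\end{remark}

\section{The invariants of the half-integral part}\label{sec invariants}

Fix an irreducible half-integral $\sigma$. A \emph{small monomial} is a product $M$ of factors $u_j\nu^y$ with $0<y<\frac12$. Let $O(M)$ be the set of vertices that occur in $M$ an odd number of times.

By Proposition \ref{prop nonint} and Lemma \ref{lem pairs}, $M\rtimes\sigma$ is irreducible. For $\frac12<t<1$, the representation $u_k\nu^t\times M\rtimes\sigma$ is irreducible unless $M$ has the factor $u_k\nu^{1-t}$. In these irreducible representations the order of the factors and the signs of the exponents do not matter.

\begin{lemma}\label{lem small}
The representation $M\rtimes\sigma$ is unitary if and only if $O(M)\in\cO(\sigma)$. Suppose that $\frac12<t<1$ and that $t+y<1$ for all exponents $y$ of $M$. Then $u_k\nu^t\times M\rtimes\sigma$ is unitary if and only if $u_k\nu^{2/3}\times U_{O(M)}\nu^{1/4}\rtimes\sigma$ is.
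\end{lemma}

\begin{proof}
By (H2) we may move every $y$ to $\frac14$ and $t$ to $\frac23$. A repeated factor can be rewritten as $u_j\nu^{1/4}\times u_j\nu^{-1/4}$, which is unitary. It can then be removed by (H1).
\end{proof}

Let $K_O$ be the leading coefficient of $J_{U_O,\sigma}$. Since $U_O$ is self-dual, we regard it as an endomorphism of $U_O\rtimes\sigma$. Put $\cO^0(\sigma)=\{O\ |\ K_O\text{ is a scalar}\}$.

\begin{prop}\label{prop coset}
Suppose that $\cO(\sigma)\neq\emptyset$. Then $\cO^0(\sigma)$ is a group, and $\cO(\sigma)$ is one of its cosets. The number $\kappa_k(\sigma)$ in \eqref{kappa} does not depend on the choice of $O$.
\end{prop}

\begin{proof}
Let $\Pi=\tau\rtimes\sigma$ be irreducible, where $\tau$ has real coordinates, none of them in $\frac12\Z$. By \eqref{factor} and Proposition \ref{prop nonint}, the leading coefficient $K$ of $J_{U_O,\Pi}$ is conjugate to a non-zero multiple of the operator induced from $K_O$.

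If $\Pi$ is unitary, then $J_{U_O,\Pi}(\epsilon)$ is a multiple of a unitary operator for imaginary $\epsilon$. So $K$ is invertible. A unitary $\Pi$ exists because $\cO(\sigma)\neq\emptyset$. Hence $K_O$ is invertible for every $O$, and its square is a scalar.

Return to a general $\Pi$. Let $\langle\ ,\ \rangle$ be the form on $U_O\rtimes\Pi$ induced from that of $\Pi$, and normalize $K$ to be self-adjoint. For small $y>0$, the irreducible representation $U_O\nu^y\rtimes\Pi$ has the same signature as $\langle K\,\cdot\,,\cdot\,\rangle$. With (H1), this gives two statements.
\begin{itemize}
\item[(a)] If $O\in\cO^0(\sigma)$, then $U_O\nu^y\rtimes\Pi$ is unitary if and only if $\Pi$ is.
\item[(b)] If $\Pi$ and $U_O\nu^y\rtimes\Pi$ are both unitary, then $O\in\cO^0(\sigma)$.
\end{itemize}
Take $\Pi=U_{O_1}\nu^{1/4}\rtimes\sigma$ with $O_1\in\cO(\sigma)$. By Lemma \ref{lem small}, we get $\cO(\sigma)=O_1+\cO^0(\sigma)$. This holds for every $O_1\in\cO(\sigma)$, so $\cO^0(\sigma)$ is a group. The last assertion follows from (a) and Lemma \ref{lem small}, applied to the representation in \eqref{kappa}.
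\end{proof}

\begin{remark}
If $\sigma$ is unitary, then $\cO(\sigma)=\cO^0(\sigma)$. If $\sigma$ is an Arthur representation of a quasi-split group, the eigenvalues of $K_O$ are the subject of the local intertwining relation \cite[\S2.4]{Art13}. We do not use this.
\end{remark}

\begin{prop}\label{prop flip}
Let $M$ be a small monomial, and let $k$ be a vertex such that
\[O(M)+\{k\}+\vv(k)\in\cO(\sigma),\qquad O(M)+\{k\}+\hh(k)\in\cO(\sigma).\]
Let $0<t_0<\frac12$, and suppose that $u_k\nu^{t_0}$ is not a factor of $M$. Then $u_k\nu^{1-t_0}\times M\rtimes\sigma$ is unitary if and only if the number of factors $u_k\nu^y$ of $M$ with $y>t_0$ is congruent to $\kappa_k(\sigma)$ modulo $2$.
\end{prop}

\begin{proof}
By (H2) we may assume that the exponents of $M$ are distinct. Consider $\Pi_t=u_k\nu^t\times M\rtimes\sigma$ for $\frac12<t\leq1-t_0$. For $t$ close to $\frac12$, it is unitary if and only if $\kappa_k(\sigma)=0$, by Lemma \ref{lem small}. The points of reducibility are $t=1-y$, where $u_k\nu^y$ is a factor of $M$ and $y>t_0$. It suffices to show that unitarity changes at each of them.

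Write $M=u_k\nu^y\times M'$. By Theorem \ref{thm T}, the representation $\Pi_{1-y}$ has the two constituents
\[U_{\vv(k)}\nu^{\frac12-y}\times M'\rtimes\sigma,\qquad U_{\hh(k)}\nu^{\frac12-y}\times M'\rtimes\sigma .\]
Both are unitary, by the hypothesis and Lemma \ref{lem small}. Factor the intertwining operator as in \eqref{factor}. By Lemma \ref{lem pairs} and Proposition \ref{prop nonint}, every factor has invertible leading coefficient except the one exchanging $u_k\nu^y$ and $u_k\nu^{-t}$. So the two constituents lie in Jantzen layers at odd distance, by \eqref{odd}. Now (H3) applies.
\end{proof}

\section{Proof of the main results}\label{sec proof}

Theorem \ref{thm components}(1) is Proposition \ref{prop exist}. We write $X_{i,k}$ for the representation $X_k$ on the line $x_i$. Up to contragredient, $X_{i,k}$ is $u_k\nu^{t_{i,k}}$ and $X'_{i,k}$ is $u_k\nu^{1-t_{i,k}}$.

\begin{prop}\label{prop necessary}
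If $\pi$ in \eqref{decomp} is unitary, then $\tau_i=\tau_{x_i}(g_i)$ with $g_i$ admissible, for every $i$.
\end{prop}

\begin{proof}
Write $\pi=\tau_i\rtimes\pi'$ and $X=X_{i,k}$. The representation $X\times X^\vee\rtimes\pi$ is unitary, by Theorem \ref{thm GL}, and hence semisimple. By Proposition \ref{prop nonint} it is isomorphic to $(X\times\tau_i\times X)\rtimes\pi'$, and $X\times\tau_i\times X$ is semisimple too.

Let $S$ be a constituent of $X\times\tau_i$. Then $S\times X$ is semisimple and has an irreducible socle, so it is irreducible. By Proposition \ref{prop heights}(2), the terms of $S$ have non-negative $k$-coordinate. Hence the terms of $\tau_i$ have $k$-coordinate at least $-1$. This holds for every $k$, and Proposition \ref{prop converse} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main} and Corollary \ref{cor stable}]
By Proposition \ref{prop necessary}, we may assume that $\tau_i=\tau_{x_i}(g_i)$. Let $P_i$ be the heap of $g_i$, and let $e_i(I)$ be the position of an ideal $I\subset P_i$. Put
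\[\Sigma=\prod_i\prod_{k\in R_i}X_{i,k}\times X_{i,k}^\vee .\]
This representation is irreducible and unitary. The constituents of $\Sigma\rtimes\pi$ are
\[\Pi_{\underline I}=\prod_i\Big(X_i^{e_i(I_i)}\prod_{k\in R_i}X_{i,k}^2\Big)\rtimes\sigma,\]
where $\underline I=(I_1,\dots,I_r)$ runs over the tuples of ideals. Each has the form $M\rtimes\sigma$ for a small monomial $M$. They are pairwise non-isomorphic and Hermitian. Therefore the induced form makes $\Sigma\rtimes\pi$ their orthogonal direct sum. Indeed, the form is non-degenerate on each irreducible subrepresentation, since otherwise that constituent would occur twice. This proves Corollary \ref{cor stable}.

By (H1), $\pi$ is unitary if and only if all the $\Pi_{\underline I}$ are unitary and the form has the same sign on all of them.

\emph{Unitarity of the summands.} By Lemma \ref{lem small}, $\Pi_{\underline I}$ is unitary if and only if the set of odd coordinates of $\sum_ie_i(I_i)$ lies in $\cO(\sigma)$. Adding a letter $k$ to one ideal changes this set by $\partial k$. By Proposition \ref{prop coset}, all the $\Pi_{\underline I}$ are unitary if and only if (U1) holds. We assume (U1) from now on.

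\emph{Comparison of the signs.} Any two tuples are connected by adding or removing one letter at a time. So it suffices to compare $\underline I$ with a tuple $\underline I'$ obtained by adding to $I_i$ a letter $k$.

Let $\Sigma'$ be $\Sigma$ without the factor $X_{i,k}\times X_{i,k}^\vee$. Expand $\Sigma'\rtimes\pi$ in the Grothendieck group. The terms in which $X_{i,k}$ has non-negative exponent are irreducible. The others come in pairs, and by \eqref{exchange} each pair adds up to an irreducible representation. As before, $\Sigma'\rtimes\pi$ is the orthogonal sum of these constituents. The pair $\underline I,\underline I'$ gives a summand
\[\pi'=u_k\nu^{1-t_{i,k}}\times M\rtimes\sigma,\qquad X_{i,k}\times X_{i,k}^\vee\rtimes\pi'=\Pi_{\underline I}\oplus\Pi_{\underline I'} .\]
Here $M$ is a small monomial. Its factors with vertex $k$ are the $u_k\nu^{t_{l,k}}$ with $l\neq i$, and their multiplicities are congruent to $e_l(I_l)_k$ modulo $2$.

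By (H1), the signs on $\Pi_{\underline I}$ and $\Pi_{\underline I'}$ agree if and only if $\pi'$ is unitary. The hypothesis of Proposition \ref{prop flip} says exactly that these two summands are unitary. So the signs agree if and only if
\begin{equation}\label{sign}
\sum_{l\,:\,t_{l,k}>t_{i,k}}e_l(I_l)_k\equiv\kappa_k(\sigma)\pmod2 .
\end{equation}
Thus $\pi$ is unitary if and only if \eqref{sign} holds for all $i$, all $k\in R_i$ and all ideals $I_l$ with $l\ne i$.

The left side of \eqref{sign} is independent of the ideals, modulo $2$, if and only if no $R_l$ with $t_{l,k}>t_{i,k}$ contains a neighbor of $k$. For integral $k$ this inequality means $x_l>x_i$, and for the other vertices it means $x_l<x_i$. Of two neighbors, exactly one is integral. So independence for all $i$ and $k$ is condition (U2). For empty ideals, \eqref{sign} is condition (U3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm components}(2)]
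One direction is Proposition \ref{prop necessary}. For the other, let $g$ be admissible. Choose a finite set $O_0$ containing the support of $g$, the set $R(g)$ and the neighbors of its vertices. Let $\sigma_0$ be the trivial representation of $\Sp_0$ or of $\SO(|p-q|)$, and let $\sigma$ be an irreducible summand of $U_{O_0}\rtimes\sigma_0$. It is unitary and half-integral.

Let $k\in O_0$. Then $\sigma\subset u_k\rtimes\sigma'$ for an irreducible unitary half-integral $\sigma'$. By Lemma \ref{lem small}, the representation $u_k\nu^{1/4}\times u_k\nu^y\rtimes\sigma'$ is unitary for $0<y<\frac12$. Letting $y\to0$ shows that $\{k\}\in\cO(\sigma)$. Hence $\cO(\sigma)=\cO^0(\sigma)$ contains all subsets of $O_0$.

For each $k\in R(g)$ with $\kappa_k(\sigma)=1$, choose a new line on which $X_k$ has an exponent of larger absolute value than on the line $x$. Take these lines to be distinct, and put the component $X_k$ on the line chosen for $k$. Its vector $\one_k$ is admissible and has no non-empty play. Together with $\tau_x(g)$ and $\sigma$, these components satisfy (U1), (U2) and (U3).
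\end{proof}

\begin{exmp}\label{ex GL3}
Let $j=(1,1)$ and $k=(0^+,1)$, so that $j\to k$. Put
\[g=-\one_j+\one_{(0^-,1)}+\one_{(2,1)}+\one_{(0^+,2)} .\]
The plays are the empty word, $j$ and $jk$. So $g$ is admissible, and \eqref{exchange} gives
\[Z_x(g)=X'_jX'_k-X_{(0^-,1)}X_{(2,1)} .\]
Thus $\tau_x(g)$ is the Langlands quotient of the reducible representation $\delta_1\nu^{x+1/2}\times\nu^{x-1}$ of $\GL_3(\R)$. It is not a product of twisted Speh representations. By Theorem \ref{thm components}, it is nevertheless a component of unitary representations for every $0<x<\frac12$.
\end{exmp}

\end{document}
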